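\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\V{{\bf V}}
\def\W{{\bf W}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\m{{\mathfrak m}}
\def\s{{\mathfrak s}}
\newcommand{\liek}{\mathfrak{k}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hx}{\hat{x}}
\newcommand{\Mob}{\mbox{\bf M\"ob}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
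\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{A Uniformization Theorem for Closed Parabolic Geometries\\ with Semisimple Automorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a semisimple Lie group $H$ without compact factors act by automorphisms of a parabolic geometry modeled on $G/P$, on a closed manifold $M$. We prove that either $\h$ embeds in a proper parabolic subalgebra of $\g$, or the geometry is flat and $M$ is a quotient of the universal cover of $G/P$. This criterion is sharp for every model. Nothing is assumed about the real rank, the fundamental group, analyticity, or the normalization of the Cartan connection. The proof rests on an embedding theorem for tractor bundles which holds at every point and needs no invariant measure. As an application, we obtain global rigidity of smooth conformal actions of ${\rm SU}(p',q')$, ${\rm Sp}(1,k)$ and $F_4^{-20}$ in their minimal index.

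\medskip\noindent
\emph{Key words:} Cartan geometries; parabolic geometries; tractor bundles; semisimple transformation groups; conformal manifolds; geometric invariant theory

\noindent
\emph{2020 Mathematics Subject Classification:} 53C15; 53C18; 53C24; 22F50; 57S20
\end{abstract}

\section{Introduction}

By the theorem of Ferrand and Obata \cite{LF,Ob}, the round sphere is the only closed Riemannian manifold with noncompact conformal group. The sphere is a flag manifold of ${\rm O}(1,n+1)$, and conformal structures are its curved analogues. Every flag manifold $G/P$ has such analogues, the parabolic geometries, and one may ask which groups of automorphisms are large enough to single out the model among them.

This article answers the question for connected semisimple groups without compact factors, and for all models at once. The answer depends only on the Lie algebras of the acting group and of $G$.

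\subsection{Parabolic geometries and uniformization}

Let $G$ be a semisimple Lie group and $P<G$ a parabolic subgroup. A parabolic geometry $(M,\hat M,\omega)$ modeled on $(\g,P)$ is a principal $P$-bundle $\hat M\to M$ with a $\g$-valued Cartan connection $\omega$; our conventions are in Section~\ref{sec.cartan}. Conformal, projective, CR and almost quaternionic structures are examples. We call the geometry \emph{closed} if $M$ is compact, connected and without boundary.

A flat geometry has a developing map $\widetilde M\to G/P$, which is a local diffeomorphism. We say that the geometry is \emph{uniformized} if it is flat and this map is a covering. In that case
\[
M\cong \Lambda\backslash\widetilde{G/P}
\]
for a discrete group $\Lambda$ of automorphisms of the universal cover of the model. This is much stronger than flatness. The Hopf manifold $(\R^n\setminus\{0\})/\langle 2\,{\rm Id}\rangle$, for instance, has a flat projective structure invariant by ${\rm SL}(n,\R)$, and is not uniformized.

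Frances extended the Ferrand--Obata theorem to regular parabolic geometries of real rank one \cite{Fr1}. In higher rank, even an essential automorphism group does not force a closed geometry to be flat \cite{Er,Fr2}, so a condition on the size of the group is needed.

\subsection{Embedding theorems and rigidity}

The main source of such conditions has been the embedding theorem of Zimmer and Gromov \cite{Gr,Zi1}, applied to an amenable subgroup and one of its invariant measures. Zimmer bounded the real rank of a semisimple group acting conformally on a closed manifold \cite{Zi2}. For simple groups attaining the bound, Bader--Nevo \cite{BN} identified the group and Frances--Zeghib \cite{FZ} the manifold. Bader, Frances and Melnick then proved that a closed, regular parabolic geometry is uniformized if it has a connected automorphism group $H$ for which $\Ad H$ has the same real rank as $G$ \cite[Theorem~1.5]{BFM}.

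Below the maximal rank, conformal actions have been studied one family of groups at a time. Let $M$ be closed, of signature $(p,q)$ with $p\le q$. Pecastaing proved uniformization for ${\rm SU}(1,k)$ when $p=1$ \cite[Corollary~1]{Pe1}. For ${\rm Sp}(1,k)$ he obtained $p\ge3$, with conformal flatness when $p=3$. For $F_4^{-20}$ he obtained $p\ge9$, and left open whether $p=9$ implies flatness \cite[Theorems~1 and~2]{Pe2}.

Melnick and Neusser extended the embedding theorem to tractor bundles. They showed that an action of ${\rm SU}(p',q')$ with $p'<q'$ requires $p\ge2p'-1$, and that equality implies uniformization provided $M$ is real-analytic and simply connected \cite[Theorems~1.2 and~1.3]{MN}. They also asked whether the Lie algebra of a simple group acting on a closed parabolic geometry must embed in $\g$ \cite[Question~1.4]{MN}.

\subsection{Results}

Throughout the article, $H$ is a connected semisimple Lie group without compact factors. Its actions on manifolds are smooth and locally faithful.

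\begin{thm}\label{thm.main}
Let $H$ act by automorphisms of a closed parabolic geometry modeled on $(\g,P)$. Then at least one of the following holds.
\begin{enumerate}
\item[$(1)$] The Lie algebra $\h$ embeds in a proper parabolic subalgebra of $\g$.
\item[$(2)$] The geometry is uniformized, its holonomy group is relatively compact in $G$, and $H$ acts through an embedding $\h\to\g$.
\end{enumerate}
\end{thm}

The first alternative cannot be narrowed, for any choice of $P$.

\begin{thm}\label{thm.sharp}
If $\h$ embeds in a proper parabolic subalgebra of $\g$, then a group locally isomorphic to $H$ acts on a closed, flat geometry modeled on $(\g,P)$ which is not uniformized.
\end{thm}

Thus \emph{$\h$ forces uniformization if and only if it embeds in no proper parabolic subalgebra of $\g$}. A semisimple subalgebra of a proper parabolic has smaller real rank than $\g$, so Theorem~\ref{thm.main} contains the semisimple case of \cite[Theorem~1.5]{BFM}, without the regularity assumption. It applies as well to groups of rank one, in models of higher rank. Both alternatives give an embedding $\h\to\g$, so the question of Melnick and Neusser has a positive answer for noncompact $H$. Compact groups must be excluded: ${\rm SU}(3)$ acts conformally on $\C{\rm P}^2$, and $\su(3)$ does not embed in $\so(1,5)$.

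In conformal geometry the model is the M\"obius space $\Mob^{p,q}$, the projectivized null cone of $\R^{p+1,q+1}$. The following corollary removes analyticity and simple connectivity from the rigidity theorem of \cite{MN}, and gives global conclusions in both cases of \cite{Pe2}.

\begin{cor}\label{cor.conf}
Let $H$ act conformally on a smooth, closed pseudo-Riemannian manifold $M$ of signature $(p,q)$, with $p\le q$ and $p+q\ge3$. Then $M$ is conformally equivalent to a quotient of the universal cover of $\Mob^{p,q}$, unless $\h$ embeds in
\[
\lsl(j,\R)\oplus\so(p+1-j,q+1-j)\qquad\text{for some } 1\le j\le p+1 .
\]
In particular, $M$ is such a quotient if $H$ is locally isomorphic to
\begin{itemize}
\item ${\rm SU}(p',q')$ with $0<p'<q'$, and $p=2p'-1$;
\item ${\rm Sp}(1,k)$ with $k\ge2$, and $p=3$;
\item $F_4^{-20}$, and $p=9$.
\end{itemize}
\end{cor}

Smaller groups, even ${\rm SL}(2,\R)$, force uniformization if they act in a suitable way at one point. Call a homomorphism $\h\to\g$ \emph{irreducible} if its image lies in no proper parabolic subalgebra. An action of $H$ determines, for each $\hx\in\hat M$, a linear map
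\begin{equation}\label{eq.iota}
\iota_{\hx}\colon\h\to\g,\qquad \iota_{\hx}(X)=\omega_{\hx}\Bigl(\tfrac{\rm d}{{\rm d}t}\big|_{0}\,{\rm e}^{tX}\hx\Bigr).
\end{equation}

\begin{thm}\label{thm.point}
Every irreducible embedding $\varphi\colon\h\to\g$ has a neighborhood $\mathcal N$, in the space of linear maps $\h\to\g$, with the following property. If $H$ acts on a closed parabolic geometry modeled on $(\g,P)$, and $\iota_{\hx}\in\mathcal N$ for a single $\hx\in\hat M$, then the geometry is uniformized.
\end{thm}

The dichotomy extends to arbitrary groups of automorphisms, discrete ones included, through their action on parallel tractors.

\begin{thm}\label{thm.tractor}
Let $\Gamma$ be any group of automorphisms of a closed parabolic geometry modeled on $(\g,P)$. Let $\cS$ be the space of sections of a tractor bundle which are parallel for the tractor connection. If the Zariski closure of the image of $\Gamma$ in $\GL(\cS)$ contains $H$, then either $\h$ embeds in a proper parabolic subalgebra of $\g$, or the geometry is uniformized.
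\end{thm}

The proofs use the invariant theory of $G$ in place of invariant measures. A tractor field takes its values in a $G$-module, and invariant polynomials of these values are bounded functions on $M$. For equivariant fields this boundedness attaches to every point a homomorphism $\h\to\g$, which we call the \emph{type} (Theorem~\ref{thm.embedding}). For the field formed by the Killing fields together with the curvature, the type is injective (Proposition~\ref{prop.injective}).

Suppose that the type is irreducible at one point. At nearby points, the kernel of the curvature is then an $\h$-submodule of $\g$. It contains $\p$, and irreducibility forces it to be all of $\g$. The same reasoning shows that the tractor field is parallel, which carries the conclusion to all of $M$ and confines the holonomy to a compact group (Theorem~\ref{thm.unif}).

Our results give no restriction on the curvature in alternative~(1), so they do not address the Lorentzian Lichnerowicz conjecture. Nor do they cover the non-semisimple groups allowed in \cite{BFM}.

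\section{Background}

\subsection{Cartan geometries and tractor connections}\label{sec.cartan}

We refer to \cite{CS} for the material of this subsection. The group $G$ is a linear semisimple Lie group with finitely many components. The subgroup $P$ is closed, its Lie algebra $\p$ is a proper parabolic subalgebra containing no nonzero ideal of $\g$, and $G/P$ is connected. All modules are real and finite-dimensional.

A Cartan connection on a principal $P$-bundle $\hat M\to M$ is a $P$-equivariant form $\omega\in\Omega^1(\hat M,\g)$ which is an isomorphism on each tangent space and reproduces the generators of the $P$-action. Its curvature function is
\[
\kappa\colon\hat M\to\Lambda^2\g^*\otimes\g,\qquad
\kappa_{\hx}(Y,Z)={\rm d}\omega\bigl(\omega_{\hx}^{-1}Y,\omega_{\hx}^{-1}Z\bigr)+[Y,Z].
\]
This function is $P$-equivariant, and $\kappa_{\hx}(Y,\cdot)=0$ for $Y\in\p$. The form $\omega$ extends to a principal connection on $\hat M\times_PG$, which is flat exactly when $\kappa=0$. In that case the developing map is equivariant with respect to the holonomy of this connection.

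Let $\W$ be a $G$-module. Sections of the tractor bundle $\hat M\times_P\W$ are the smooth maps $w\colon\hat M\to\W$ with $w(\hx p)=p^{-1}w(\hx)$. The tractor connection is
\begin{equation}\label{eq.nabla}
(\nabla w)_{\hx}(Y)={\rm d}w\bigl(\omega_{\hx}^{-1}Y\bigr)+Y w(\hx),\qquad Y\in\g .
\end{equation}
We view $\nabla w$ as a section of the tractor bundle with fiber $\Hom(\g,\W)$. Its values vanish on $\p$.

If $\nabla w=0$ over a connected open set, the $G$-equivariant extension of $w$ to $\hat M\times_PG$ is constant along horizontal curves over that set. There, $w$ takes its values in a single $G$-orbit. If the set is all of $M$, the holonomy group is conjugate into the stabilizer of a value of $w$.

The group $\Aut(M,\omega)$ consists of the bundle automorphisms of $\hat M$ preserving $\omega$. Suppose that $H$ acts by automorphisms. An infinitesimal automorphism vanishing at one point of $\hat M$ is zero, so the maps \eqref{eq.iota} are injective. They satisfy
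\begin{gather}
\iota_{h\hx}=\iota_{\hx}\circ\Ad h^{-1},\label{eq.equiv}\\
\kappa_{\hx}(\iota_{\hx}X,\iota_{\hx}Y)=[\iota_{\hx}X,\iota_{\hx}Y]-\iota_{\hx}[X,Y].\label{eq.curv}
\end{gather}
The first identity expresses the invariance of $\omega$. For the second (see \cite[Section~2.1]{BFM}), let $X^*$ be the vector field appearing in \eqref{eq.iota}. Then $[X^*,Y^*]=-[X,Y]^*$, and \eqref{eq.equiv} gives $X^*.\,\iota(Y)=-\iota[X,Y]$. Hence ${\rm d}\omega(X^*,Y^*)=-\iota[X,Y]$.

\subsection{Closed orbits and stable vectors}

Let $B$ be the Killing form of $\g$. An element $E\in\g$ is \emph{split} if $\ad E$ is diagonalizable over $\R$. The sum $\q(E)$ of its eigenspaces for nonnegative eigenvalues is a parabolic subalgebra, and the proper parabolic subalgebras are the $\q(E)$ with $E\ne0$.

Fix a Cartan decomposition $\g=\liek\oplus\m$, with $G=K\exp\m$ and $K$ compact. Elements of $\m$ are split. Every $G$-module $\W$ has a $K$-invariant scalar product for which $\m$ acts by symmetric operators. For $E\in\m$, the function $t\mapsto\|{\rm e}^{tE}w\|^2$ is a nonnegative combination of exponentials, hence convex. We denote stabilizers by subscripts.

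\begin{thm}[\cite{Bi,Lu1,RS}]\label{thm.git}
Let $\W$ be a $G$-module with such a scalar product.
\begin{enumerate}
\item[$(1)$] An orbit is closed if and only if it contains a vector $w$ of minimal norm. For such a vector, $G_w=K_w\exp\m_w$.
\item[$(2)$] The closure of an orbit $Gw$ contains exactly one closed orbit. If $Gw$ is not closed, there is $E\in\m$ such that $\lim_{t\to\infty}{\rm e}^{tE}w$ exists and lies on this closed orbit.
\item[$(3)$] Only finitely many closed orbits give the same values to all $G$-invariant polynomials on $\W$.
\end{enumerate}
\end{thm}

For (1) and (2), see also \cite[Theorem~1.1]{BL}. Point (3) holds because the complexification of a closed orbit is closed \cite{Bi}, invariant polynomials separate closed complex orbits, and a complex orbit contains finitely many real orbits \cite{BHC}. By (1), the form $B$ is nondegenerate on $\g_w$ whenever $Gw$ is closed.

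A vector $w$ is \emph{stable} if the map $g\mapsto gw$ from $G$ to $\W$ is proper. Equivalently, $Gw$ is closed and $G_w$ is compact. If $w$ is stable, so is $(w,w')$ for any vector $w'$ of any other module.

\begin{lem}\label{lem.stable}
Let $w\in\W$.
\begin{enumerate}
\item[$(1)$] If $w$ is not stable, each vector of the closed orbit in $\overline{Gw}$ is annihilated by a nonzero split element of $\g$.
\item[$(2)$] If $w$ is stable, it has a neighborhood $N$ such that, for every $C>0$, the set
\[
\{g\in G\mid \|gw'\|\le C\text{ for some }w'\in N\}
\]
is relatively compact. In particular, all vectors in $N$ are stable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to treat one vector of the closed orbit. If $Gw$ is not closed, the element $E$ of Theorem~\ref{thm.git}\,(2) is nonzero and annihilates the limit. If $Gw$ is closed, take $w$ of minimal norm. Since $G_w$ is not compact, $\m_w\neq0$.

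(2) By properness, there is $T>0$ with $\|{\rm e}^{TE}w\|^2\ge\|w\|^2+2$ for all unit vectors $E\in\m$. For $w'$ in a neighborhood $N$ of $w$, we then have $\|{\rm e}^{TE}w'\|^2\ge\|w'\|^2+1$ for all such $E$. Convexity gives $\|k{\rm e}^{tE}w'\|^2\ge t/T$ for all $k\in K$ and $t\ge T$.
\end{proof}

\subsection{Irreducible homomorphisms}

We will use the following theorem of Mostow \cite{Mo}. Given a homomorphism $\varphi\colon\h\to\g$ and a Cartan involution $\theta_{\h}$ of $\h$, there is a Cartan involution $\theta$ of $\g$ with $\theta\circ\varphi=\varphi\circ\theta_{\h}$.

\begin{lem}\label{lem.irr}
For a homomorphism $\varphi\colon\h\to\g$, the following are equivalent:
\begin{enumerate}
\item[$(1)$] $\varphi$ is irreducible;
\item[$(2)$] no nonzero split element of $\g$ centralizes $\varphi(\h)$;
\item[$(3)$] $B$ is negative definite on the centralizer of $\varphi(\h)$.
\end{enumerate}
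\end{lem}

\begin{proof}
The centralizer of a split element $E$ is a Levi subalgebra of $\q(E)$. By the Levi--Malcev theorem, every semisimple subalgebra of $\q(E)$ is conjugate into it. This gives the equivalence of (1) and (2). For $\theta$ as above, the centralizer of $\varphi(\h)$ is $\theta$-invariant. Under (2) it meets $\m$ trivially, so it lies in $\liek$, which gives (3). Finally, $B(E,E)>0$ for nonzero split $E$, so (3) implies (2).
\end{proof}

Let $\W$ be a $(G\times H)$-module. We say that $w\in\W$ is \emph{$\varphi$-fixed} if
\[
\varphi(X)w+Xw=0\qquad\forall X\in\h .
\]
In this case ${\rm e}^{\varphi(X)}w={\rm e}^{-X}w$, so the orbit $Gw$ is $H$-invariant. The next lemma is a real version of a criterion of Luna and Kempf \cite{Ke,Lu2}.

\begin{lem}\label{lem.closed}
If $\varphi$ is irreducible and $w$ is $\varphi$-fixed, then $Gw$ is closed.
\end{lem}

\begin{proof}
We may assume that $G$ is connected. Choose $\theta$ and $\theta_{\h}$ as above, and a scalar product on $\W$ adapted to the Cartan involution $\theta\oplus\theta_{\h}$. The transpose of the operator $D_X=\varphi(X)+X$ is $-D_{\theta_{\h}X}$, so both operators annihilate $w$. Hence, for $Y\in\g$,
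\[
\bigl\langle[\varphi(X),Y]w,w\bigr\rangle=\langle D_XYw,w\rangle-\langle YD_Xw,w\rangle=0 .
\]
The linear form $Y\mapsto\langle Yw,w\rangle$ is therefore invariant by $\varphi(\h)$. It vanishes on $\liek$, so it equals $B(E,\cdot)$ for some $E\in\m$ centralizing $\varphi(\h)$. By Lemma~\ref{lem.irr}, $E=0$. Each convex function $t\mapsto\|{\rm e}^{tY}w\|^2$, with $Y\in\m$, now has a critical point at $0$. Thus $w$ has minimal norm in its orbit, and Theorem~\ref{thm.git}\,(1) applies.
\end{proof}

The following consequence is the reason for the vanishing of the curvature in Section~\ref{sec.unif}.

\begin{cor}\label{cor.span}
If $\varphi$ is irreducible, the only $\varphi(\h)$-invariant subspace of $\g$ containing $\p$ is $\g$.
\end{cor}

\begin{proof}
Write $\p=\q(E_0)$, and let $\mathfrak n$ be the $B$-orthogonal complement of such a subspace. It is $\varphi(\h)$-invariant and contained in $\p^\perp$, the sum of the positive eigenspaces of $\ad E_0$. Suppose $d=\dim\mathfrak n>0$, and let $v$ span the line $\Lambda^d\mathfrak n\subset\Lambda^d\g$. Since $\h$ is semisimple, $\varphi(\h)$ annihilates $v$. Lemma~\ref{lem.closed}, with $H$ acting trivially, shows that $Gv$ is closed. But ${\rm e}^{-tE_0}v\to0$ as $t\to\infty$, a contradiction.
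\end{proof}

\section{Embedding theorem}

\subsection{The type of an invariant closed orbit}

In this subsection, $\W$ is a $(G\times H)$-module.

\begin{lem}\label{lem.type}
Suppose that $Gw$ is closed and $H$-invariant. For each $X\in\h$ there is a unique $\psi_w(X)\in\g_w^\perp$ with $\psi_w(X)w+Xw=0$. The map $\psi_w\colon\h\to\g$ is a homomorphism, and its image centralizes $\g_w$.

If $w$ is stable, $\psi_w$ is the only homomorphism $\varphi$ for which $w$ is $\varphi$-fixed.
\end{lem}

\begin{proof}
Write $\s=\g_w$ and $\psi=\psi_w$. The closed orbit $Gw$ is an embedded submanifold containing $Hw$, so $\h w\subseteq\g w$. Since $\g=\s\oplus\s^\perp$, the element $\psi(X)$ exists and is unique.

The annihilator of $w$ in $\g\oplus\h$ is a subalgebra which contains $(\psi(X),X)$ and has $\s$ as an ideal. Therefore $[\psi(X),\s]\subseteq\s$. Also $[\s^\perp,\s]\subseteq\s^\perp$, so $[\psi(X),\s]=0$. Invariance of $B$ then gives $[\psi(X),\psi(Y)]\in\s^\perp$. As $([\psi(X),\psi(Y)],[X,Y])$ annihilates $w$, uniqueness shows that $\psi$ is a homomorphism.

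If $w$ is $\varphi$-fixed, then $\varphi-\psi$ takes values in $\s$. Because $\s$ commutes with $\psi(\h)$, this difference is a homomorphism $\h\to\s$. When $w$ is stable, $\s$ is the Lie algebra of a compact group. The difference then vanishes, since $\h$ has no compact factors.
\end{proof}

We call $\psi_w$ the \emph{type} of $w$. Note that $\psi_{gw}=\Ad g\circ\psi_w$.

\begin{lem}\label{lem.open}
Suppose that $w$ is stable, $Gw$ is $H$-invariant, and $\psi_w$ is irreducible. Then $w$ has a neighborhood consisting of stable vectors, in which every vector with $H$-invariant orbit has irreducible type.
\end{lem}

\begin{proof}
Vectors near $w$ are stable by Lemma~\ref{lem.stable}\,(2). Suppose that vectors $w_k\to w$ have $H$-invariant orbits, and that their types $\psi_k$ are not irreducible.

Let $X\in\h$ be nilpotent. The vectors ${\rm e}^{\psi_k(X)}w_k={\rm e}^{-X}w_k$ are bounded, so by Lemma~\ref{lem.stable}\,(2) the elements ${\rm e}^{\psi_k(X)}$ remain in a compact subset of $G$. The operator $\ad\psi_k(X)$ is nilpotent, so it is a fixed polynomial in $\Ad{\rm e}^{\psi_k(X)}$. Thus $\psi_k(X)$ is bounded. Nilpotent elements span $\h$, because $\h$ has no compact factors. Along a subsequence, $\psi_k$ therefore converges to a homomorphism for which $w$ is fixed. By Lemma~\ref{lem.type}, the limit is $\psi_w$.

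By Lemma~\ref{lem.irr}, each $\psi_k(\h)$ is centralized by a split element $E_k$ of norm one, for a fixed norm on $\g$. A limit point $E$ of the $E_k$ is nonzero, centralizes $\psi_w(\h)$, and satisfies $B(E,E)\ge0$. This contradicts Lemma~\ref{lem.irr}\,(3).
\end{proof}

\subsection{Equivariant tractors}\label{sec.equiv}

Let $(M,\hat M,\omega)$ be a closed geometry modeled on $(\g,P)$, and let $\Gamma$ be a group acting by automorphisms. Fix a linear representation of $\Gamma$, and let $\bar\Gamma$ be the Zariski closure of its image. We assume that $H$ is a subgroup of $\bar\Gamma$.

\begin{defin}
Let $\W$ be a $G$-module carrying an algebraic representation of $\bar\Gamma$ which commutes with $G$. An \emph{equivariant tractor} is a smooth map $w\colon\hat M\to\W$ such that
\[
w(\gamma\hx p)=\gamma\,p^{-1}w(\hx)\qquad\forall\gamma\in\Gamma,\ p\in P .
\]
\end{defin}

The curvature $\kappa$ is an equivariant tractor, with $\bar\Gamma$ acting trivially. If $w$ is an equivariant tractor, so is $\nabla w$, by \eqref{eq.nabla}. For another example, take for the linear representation of $\Gamma$ a finite-dimensional invariant space $\cS$ of sections of $\hat M\times_P\V$, with $\gamma s=s\circ\gamma^{-1}$. Then evaluation is an equivariant tractor with values in $\Hom(\cS,\V)$. This covers the parallel sections of any invariant connection, as considered in \cite{MN}.

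\begin{thm}\label{thm.embedding}
Let $w$ be an equivariant tractor on a closed geometry. For every $\hx\in\hat M$, the closed orbit in $\overline{G\,w(\hx)}$ is $H$-invariant.
\end{thm}

\begin{proof}
Let $F$ be the space of $G$-invariant polynomials on $\W$ of degree at most $d$. The group $\bar\Gamma$ acts algebraically on $F^*$. The formula
\[
e(x)(f)=f(w(\hx)),\qquad \hx\in\hat M_x,
\]
defines a continuous, $\Gamma$-equivariant map $e\colon M\to F^*$. Let $F_0$ be the span of its image. Since $e(M)$ is compact and invariant, $\Gamma$ acts on $F_0$ through a relatively compact group, and so preserves a scalar product on it. The Zariski closure $\bar\Gamma$ preserves $F_0$ and the same scalar product. As $H$ has no nontrivial homomorphism to a compact Lie group, it acts trivially on $F_0$. Since $d$ was arbitrary,
\[
f(hw(\hx))=f(w(\hx))
\]
for all $h\in H$ and all $G$-invariant polynomials $f$.

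Let $w_0$ lie on the closed orbit in $\overline{G\,w(\hx)}$. The polynomial $f\circ h$ is $G$-invariant, so $f(hw_0)=f(hw(\hx))=f(w(\hx))$. Moreover, each orbit $Ghw_0=hGw_0$ is closed. By Theorem~\ref{thm.git}\,(3), the connected set $Hw_0$ lies in a finite disjoint union of closed orbits. It therefore lies in $Gw_0$.
\end{proof}

The \emph{type of $w$ at $x\in M$} is the homomorphism $\psi_{w_0}$, for $w_0$ as in this proof and $\hx\in\hat M_x$. It is well defined up to conjugation in $G$.

\begin{rem}
The embedding theorems of \cite{BFM,MN} produce a subgroup of $P$, at almost every point for an invariant measure. Theorem~\ref{thm.embedding} produces a subalgebra of $\g$ at every point. In exchange, $w(\hx)$ is replaced by a limit of its translates, which may lose information or even vanish. The next subsection shows that enough survives in the case of Killing fields.
\end{rem}

\subsection{The type of an action}

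Suppose that $H$ itself acts by automorphisms. We apply Section~\ref{sec.equiv} with $\Gamma=H$ and the adjoint representation, replacing $H$ by $\Ad H<\bar\Gamma$ where needed. By \eqref{eq.equiv}, the map $\iota\colon\hat M\to\Hom(\h,\g)$ is an equivariant tractor.

\begin{prop}\label{prop.injective}
The type of the equivariant tractor $(\iota,\kappa)$ is injective at every point.
\end{prop}

\begin{proof}
For $u=(\alpha,\beta)\in\Hom(\h,\g)\oplus(\Lambda^2\g^*\otimes\g)$ and $X\in\h$, set
\[
R_u(X)=\ad\alpha(X)-\beta(\alpha(X),\cdot)\in\End\g .
\]
The second term is the curvature correction familiar from \v{C}ap's connection for infinitesimal automorphisms \cite{Ca}. For fixed $X$, the coefficients of the characteristic polynomial of $R_u(X)$ are $G$-invariant polynomials in $u$.

Take $u=(\iota_{\hx},\kappa_{\hx})$. Equation~\eqref{eq.curv} says that
\[
R_u(X)\circ\iota_{\hx}=\iota_{\hx}\circ\ad X .
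\]
Since $\iota_{\hx}$ is injective, every eigenvalue of $\ad X$ on $\h$ is an eigenvalue of $R_u(X)$. It is then also an eigenvalue of $R_{u_0}(X)$, for $u_0=(\alpha_0,\beta_0)$ on the closed orbit in $\overline{Gu}$.

Suppose that $\psi_{u_0}$ vanishes on a simple ideal $\h_1$. Then $\h_1$ annihilates $u_0$, so $\alpha_0\circ\ad X=0$ for $X\in\h_1$. It follows that $\alpha_0$ vanishes on $[\h_1,\h_1]=\h_1$, and hence $R_{u_0}(X)=0$ for $X\in\h_1$. Every element of $\h_1$ is thus $\ad$-nilpotent, which contradicts Engel's theorem.
\end{proof}

\section{Uniformization}\label{sec.unif}

\subsection{Tractors of irreducible type}

We return to the general setting of Section~\ref{sec.equiv}.

\begin{thm}\label{thm.unif}
Let $w$ be an equivariant tractor on a closed parabolic geometry. Suppose that its type is irreducible at one point. Then $w$ is parallel, the holonomy group is relatively compact in $G$, and the geometry is uniformized.
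\end{thm}

\begin{proof}
Let $U\subseteq M$ be the set of points where the type is irreducible. Membership of $x$ in $U$ depends only on the orbit $G\,w(\hx)$.

\emph{Step 1: $w$ is stable over $U$, and $U$ is open.} Let $x\in U$, and let $w_0$ lie on the closed orbit in $\overline{G\,w(\hx)}$. The stabilizer $\g_{w_0}$ centralizes $\psi_{w_0}(\h)$, so it contains no nonzero split element, by Lemma~\ref{lem.irr}. By Lemma~\ref{lem.stable}\,(1), $w(\hx)$ is stable. For $\hat y$ near $\hx$, the vector $w(\hat y)$ is stable too. Its orbit is closed, hence $H$-invariant by Theorem~\ref{thm.embedding}. Lemma~\ref{lem.open} now shows that $U$ is open.

\emph{Step 2: $\kappa$ and $\nabla w$ vanish over $U$.} Let $x\in U$, and put $\psi=\psi_{w(\hx)}$. Consider the equivariant tractor
\[
w'=(w,\nabla w,\kappa).
\]
The vector $w'(\hx)$ is stable because its first component is. By Theorem~\ref{thm.embedding} its orbit is $H$-invariant, so it has a type $\psi'$. All three components of $w'(\hx)$ are $\psi'$-fixed. Applied to the first component, the uniqueness in Lemma~\ref{lem.type} gives $\psi'=\psi$. For the other two components, we obtain
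\begin{align*}
(\nabla w)_{\hx}\bigl([\psi(X),Y]\bigr)&=(\psi(X)+X)\bigl((\nabla w)_{\hx}(Y)\bigr),\\
\kappa_{\hx}\bigl([\psi(X),Y],Z\bigr)&=\bigl[\psi(X),\kappa_{\hx}(Y,Z)\bigr]-\kappa_{\hx}\bigl(Y,[\psi(X),Z]\bigr),
\end{align*}
for all $X\in\h$ and $Y,Z\in\g$. The subspaces
\[
\{Y\in\g\mid(\nabla w)_{\hx}(Y)=0\}\qquad\text{and}\qquad\{Y\in\g\mid\kappa_{\hx}(Y,\cdot)=0\}
\]
are therefore $\psi(\h)$-invariant. Both contain $\p$, so both equal $\g$ by Corollary~\ref{cor.span}.

\emph{Step 3: $U=M$.} Let $U_0$ be a connected component of $U$. Since $w$ is parallel over $U_0$, its values there lie in a single $G$-orbit. This orbit is closed by Step~1, so it also contains the values of $w$ over $\overline{U_0}$. Hence $\overline{U_0}\subseteq U$, and $U_0$ is open and closed in $M$. As $M$ is connected, $U_0=M$.

\emph{Step 4: completeness.} The geometry is now flat, and $w$ is parallel with stable values. The holonomy group therefore lies in a compact subgroup of $G$, which preserves a Riemannian metric on $G/P$. The pullback of this metric by the developing map descends to the closed manifold $M$, so it is complete. A local isometry from a complete Riemannian manifold to a connected one is a covering.
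\end{proof}

\subsection{Proofs of the rigidity theorems}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By Proposition~\ref{prop.injective}, the type of $(\iota,\kappa)$ at any point is an embedding $\h\to\g$. If it is not irreducible, then (1) holds. If it is irreducible, Theorem~\ref{thm.unif} shows that the geometry is uniformized, with relatively compact holonomy, and that $\iota$ is parallel. By \eqref{eq.curv}, each $\iota_{\hx}$ is then an embedding of Lie algebras. The developing map based at $\hx$ carries the Killing field of $X\in\h$ to the vector field of $\iota_{\hx}(X)$ on $G/P$, which completes (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.point}]
View $\varphi$ as a vector of the $(G\times H)$-module $\Hom(\h,\g)$. It is $\varphi$-fixed, because it is a homomorphism. Its orbit is thus $H$-invariant, and closed by Lemma~\ref{lem.closed}. Its stabilizer in $\g$ is the centralizer of $\varphi(\h)$, so $\varphi$ is stable by Lemmas~\ref{lem.irr} and~\ref{lem.stable}\,(1). By Lemma~\ref{lem.type}, its type is $\varphi$ itself.

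Let $\mathcal N$ be the neighborhood given by Lemma~\ref{lem.open}. If $\iota_{\hx}\in\mathcal N$, then the orbit of $\iota_{\hx}$ is closed, hence $H$-invariant by Theorem~\ref{thm.embedding}. Its type is therefore irreducible, and Theorem~\ref{thm.unif} applies to $w=\iota$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.tractor}]
Let $\V$ be the fiber of the tractor bundle, and $w\colon\hat M\to\Hom(\cS,\V)$ the evaluation map. It is a parallel equivariant tractor, and its values are injective linear maps. Fix $\hx$ and write $w_1=w(\hx)$. All values of $w$ lie in $Gw_1$; in particular, $w_1\circ\gamma^{-1}\in Gw_1$ for all $\gamma\in\Gamma$.

Let $N<G$ be the stabilizer of the subspace $w_1(\cS)$. Its image in $\GL(\cS)$, defined through $w_1$, contains the image of $\Gamma$. The image of $G$ in $\GL(\V)$ has finite index in an algebraic group, so the image of $N$ in $\GL(\cS)$ has finite index in its Zariski closure. It therefore contains the connected group $H$. By Levi's theorem, the inclusion of $\h$ lifts to a homomorphism $\varphi$ into the Lie algebra of $N$, with
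\begin{equation}\label{eq.intertwine}
\varphi(X)\circ w_1=w_1\circ X\qquad\forall X\in\h .
\end{equation}
This equation says that $w_1$ is $\varphi$-fixed, and any homomorphism satisfying it is injective.

Suppose that $\h$ embeds in no proper parabolic subalgebra. Then $\varphi$ is irreducible, and $Gw_1$ is closed by Lemma~\ref{lem.closed}. The type $\psi_{w_1}$ also satisfies \eqref{eq.intertwine}, so it is injective, hence irreducible. Theorem~\ref{thm.unif} gives the conclusion.
\end{proof}

\subsection{Hopf manifolds and sharpness}

The examples for Theorem~\ref{thm.sharp} generalize the classical Hopf manifolds.

\begin{proof}[Proof of Theorem~\ref{thm.sharp}]
By Lemma~\ref{lem.irr}, there is an embedding $\varphi\colon\h\to\g$ whose image centralizes a nonzero split element $E$. After conjugating $\varphi$ and $E$, we may assume that $\p=\q(E_0)$, where $E$ and $E_0$ lie in the same closed Weyl chamber of a maximal abelian subspace of $\m$. Let $L$ be the identity component of the centralizer of $E$, let $o\in G/P$ be the base point, and put $a^t={\rm e}^{tE}$.

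Since $\mathfrak l\cap\p$ is parabolic in $\mathfrak l$, the orbit $F=Lo=(K\cap L)o$ is a compact submanifold. The flow $a^t$ fixes it pointwise. It is not all of $G/P$, for otherwise $E$ would lie in an ideal of $\g$ contained in $\p$. Give $G/P$ the $K$-invariant metric induced on $\g/\p$ by the scalar product $-B(\cdot,\theta\,\cdot)$. On $T_o(G/P)=\g/\p$, the operator $\ad E$ is symmetric and nonpositive, with kernel $T_oF$. By $(K\cap L)$-invariance, the linearization of the flow has these properties at every point of $F$.

It follows that the squared distance $f$ to $F$ satisfies
\[
\tfrac{\rm d}{{\rm d}t}\big|_0\,f(a^ty)\le-cf(y)\qquad\text{on }\{f\le\varepsilon\},
\]
for some small $c,\varepsilon>0$. The set $\Sigma=\{f=\varepsilon\}$ is a nonempty closed hypersurface. Let $\Omega$ be the set of points outside $F$ whose forward orbits tend to $F$. Each orbit in $\Omega$ crosses $\Sigma$ transversally and exactly once, so $(y,t)\mapsto a^ty$ is a diffeomorphism from $\Sigma\times\R$ onto the open set $\Omega$.

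The quotient $\langle a^1\rangle\backslash\Omega\cong\Sigma\times{\bf S}^1$ is compact and inherits a flat geometry modeled on $(\g,P)$. Let $M$ be one of its components. The group $L$ preserves $F$ and commutes with $a^t$, so it acts on $M$ by automorphisms. Its connected subgroup with Lie algebra $\varphi(\h)$ acts locally faithfully. The developing map of $M$ misses $F$, so $M$ is not uniformized.
\end{proof}

These examples are flat, hence regular and normal. The criterion is therefore sharp for the underlying geometric structures as well.

\section{Applications}

\subsection{Conformal geometry}

\begin{proof}[Proof of Corollary~\ref{cor.conf}]
The conformal structure has a canonical parabolic geometry with $G={\rm PO}(p+1,q+1)$ and $G/P=\Mob^{p,q}$, on which $H$ acts by automorphisms. Suppose that it is not uniformized. By Theorem~\ref{thm.main} and Lemma~\ref{lem.irr}, a copy of $\h$ in $\g$ centralizes a nonzero split element. It preserves the decomposition
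\[
\R^{p+1,q+1}=\V_+\oplus\V_0\oplus\V_-
\]
according to the sign of the eigenvalues of that element. The subspaces $\V_\pm$ are isotropic and dual to each other, of some dimension $j$ with $1\le j\le p+1$. The subspace $\V_0$ has signature $(p+1-j,q+1-j)$. This proves the first assertion.

If $\h$ is simple, it then embeds in $\lsl(p+1,\R)$ or in $\so(p,q)$. We exclude both possibilities for the three listed cases. The dimension of $\su(p',q')$ exceeds that of $\lsl(2p',\R)$, and the dimension of $\mathfrak{sp}(1,k)$ exceeds that of $\lsl(4,\R)$. The algebra $\mathfrak f_4^{-20}$ has no nontrivial representation of dimension less than $26$, so it does not embed in $\lsl(10,\R)$.

Finally, suppose that $\h$ embeds in $\so(p,q)$. Since $\dim\h\ge8$, we have $p+q\ge5$. A group locally isomorphic to $H$ then acts conformally on $\Mob^{p-1,q-1}$, a closed manifold of index $p-1$ and dimension at least $3$. This contradicts the lower bounds $2p'-1$, $3$ and $9$ on the index, from \cite[Theorem~1.3]{MN} and \cite[Theorems~1 and~2]{Pe2}.
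\end{proof}

When $p\ge2$, the universal cover of $\Mob^{p,q}$ is ${\bf S}^p\times{\bf S}^q$, so the quotient in Corollary~\ref{cor.conf} is by a finite group.

\subsection{Other parabolic geometries}

For simple $\h$, alternative~(1) of Theorem~\ref{thm.main} can be read off from the Levi subalgebras of $\g$. In the table below, $p\le q$. A group locally isomorphic to $H$ acts on a closed, non-uniformized structure of the given kind if and only if $\h$ embeds in an algebra of the last column.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|}
\hline
Geometric structure & $\g$ & $\h$ embeds in\\
\hline\hline
Projective & $\lsl(n+1,\R)$ & $\lsl(n,\R)$\\
\hline
Almost c-projective & $\lsl(n+1,\C)$ & $\lsl(n,\C)$\\
\hline
Almost quaternionic & $\lsl(n+1,{\bf H})$ & $\lsl(n,{\bf H})$\\
\hline
Conformal, signature $(p,q)$ & $\so(p+1,q+1)$ & $\so(p,q)$ or $\lsl(p+1,\R)$\\
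\hline
CR, Levi signature $(p,q)$ & $\su(p+1,q+1)$ & $\su(p,q)$ or $\lsl(p+1,\C)$\\
\hline
$(2,3,5)$-distributions & split $\g_2$ & $\lsl(2,\R)$\\
\hline
\end{tabular}
\end{center}

For example, a $(2,3,5)$-distribution on a closed manifold which is invariant by the rank-one group ${\rm SU}(1,2)$ is finitely covered by the flat distribution on ${\bf S}^2\times{\bf S}^3$.

\subsection{Rigidity from one fixed point}

Theorem~\ref{thm.point} is easiest to apply at a fixed point of an Iwasawa subgroup $AN<H$. For $\h=\lsl(2,\R)$, the following observation was used by Pecastaing \cite{Pe1}.

\begin{prop}\label{prop.fixed}
If $AN$ fixes $x\in M$, then $\iota_{\hx}$ is a Lie algebra embedding for every $\hx\in\hat M_x$.
\end{prop}

\begin{proof}
Write $\iota=\iota_{\hx}$. The set $\mathfrak c$ of those $X\in\h$ with $\iota[X,Y]=[\iota X,\iota Y]$ for all $Y\in\h$ is a subalgebra. By \eqref{eq.curv}, it contains $\iota^{-1}(\p)$, and hence $\mathfrak a\oplus\mathfrak n$.

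Let $X_-$ be a nonzero vector in a negative restricted root space. Complete it to an $\lsl_2$-triple with $X_0\in\mathfrak a$ and $X_+\in\mathfrak n$. Since $X_0,X_+\in\mathfrak c$, the map $\iota$ is a homomorphism on the span of this triple, which makes $\Hom(\h,\g)$ an $\lsl_2$-module. The vector $\iota$ of this module is annihilated by $X_0$ and $X_+$, hence also by $X_-$. Thus $X_-\in\mathfrak c$. The restricted root spaces generate $\h$, so $\mathfrak c=\h$.
\end{proof}

As an illustration, let ${\rm SL}(2,\R)$ act on a closed $n$-manifold, $n\ge2$, preserving a projective structure. Suppose that the upper triangular subgroup fixes a point at which the derivative of ${\rm diag}({\rm e}^t,{\rm e}^{-t})$ has eigenvalues ${\rm e}^{-2t},{\rm e}^{-4t},\dots,{\rm e}^{-2nt}$. Proposition~\ref{prop.fixed} gives a representation of $\lsl(2,\R)$ on $\R^{n+1}$. The tangent space at the point is $\Hom(\ell,\R^{n+1}/\ell)$, where $\ell$ is the line fixed by $P$, so the weights of this representation are $n,n-2,\dots,-n$. It is therefore irreducible. By Theorem~\ref{thm.point}, the projective structure is flat, and the manifold is a finite quotient of ${\bf S}^n$.

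\end{document}
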